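\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\ch}{\operatorname{char}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\mm}{\mathbf{m}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\begin{document}

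\title[Log-concavity of characters of the classical groups]
{Log-concavity of irreducible characters of the classical groups,
and the Chari--Fourier--Sagaki conjecture in type $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2007, Lam--Postnikov--Pylyavskyy proved Okounkov's conjecture that the
irreducible characters of $GL_n$ are log-concave in the highest weight: if
$\lambda+\mu=2\nu$, then $V(\lambda)\otimes V(\mu)$ embeds in
$V(\nu)\otimes V(\nu)$. Chari--Fourier--Sagaki conjectured a stronger
statement in every Lie type, and Speyer recently proved it in type $A$.

We show that Okounkov's log-concavity holds for all symplectic and spin
groups, with no restriction on the rank or the weights, and also for
$G_2$. For the symplectic groups we prove the full Chari--Fourier--Sagaki
conjecture, under a weaker hypothesis than the conjectured one. As
consequences, we obtain log-concavity in the highest weight for parabolic
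Verma characters, and surjections between Feigin--Loktev fusion products.

The proof compares leading forms along the diagonal of $G/B\times G/B$, and
moves them from one line bundle to another by Kawamata--Viehweg vanishing.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper concerns log-concavity of characters of complex semisimple Lie
algebras outside type $A$. Write $V(\lambda)$ for the simple module of
highest weight $\lambda$. In type $A$, the characters of the
finite-dimensional $V(\lambda)$ are log-concave in two different senses.
\begin{enumerate}
\item \emph{In the weight.} The numbers $\dim V(\lambda)_\mu$ are
log-concave as $\mu$ moves in a root direction. This is due to
Huh--Matherne--M\'esz\'aros--St.~Dizier \cite{HMMS}, and was extended to
parabolic Verma modules by Khare--Matherne--St.~Dizier \cite{KMS}.

\item \emph{In the highest weight.} If $\lambda+\mu=2\nu$, then
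$(\ch V(\nu))^2-\ch V(\lambda)\ch V(\mu)$ is the character of a module.
Okounkov proved that this difference has nonnegative monomial coefficients
\cite{Ok1} and conjectured the full statement (see \cite[\S2.5]{Ok2}),
which was established by Lam--Postnikov--Pylyavskyy \cite{LPP}.
\end{enumerate}

One theme of \cite{KMS} is to find where these phenomena stop. The first
fails for a simple module over $\mathfrak{sp}_4$ \cite{HMMS} and for Verma
modules over $G_2$ \cite{KMS}. Both fail for Jack and Macdonald polynomials
at some parameters \cite{KMS}. Does the second survive a change of Lie
type? We prove that it does, for all the classical Lie algebras and for
$G_2$.

Throughout, $h_i$ and $\omega_i$ denote the simple coroots and fundamental
weights of $\g$, and $h_\alpha$ the coroot of a root $\alpha$. We put
$\rho=\sum_i\omega_i$, and write $\Lambda^+\subset\Lambda$ for the dominant
weights in the weight lattice.

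\subsection{The Chari--Fourier--Sagaki conjecture}

The expected general principle is that a tensor product grows when its two
highest weights move closer together.

\begin{conj}[Chari--Fourier--Sagaki \cite{CFS}]\label{Ccfs}
Let $\g$ be simple, and let $\lambda,\mu,\lambda',\mu'\in\Lambda^+$ satisfy
$\lambda+\mu=\lambda'+\mu'$. Suppose that, for every positive root
$\alpha$,
\begin{equation}\label{Ecfs}
\min\{\lambda(h_\alpha),\mu(h_\alpha)\}\leq
\min\{\lambda'(h_\alpha),\mu'(h_\alpha)\}.
\end{equation}
Then $V(\lambda)\otimes V(\mu)$ embeds in $V(\lambda')\otimes V(\mu')$ as a
$\g$-module.
\end{conj}

The case $\lambda'=\mu'$ is log-concavity in the highest weight. The
conjecture was proved in \cite{CFS} for $\mathfrak{sl}_3$, and when
$\lambda+\mu$ is a multiple of a minuscule weight. Further cases in rank
two were obtained by Barth--Kus \cite{BK}. In type $A$ the statement had
been conjectured by Lam, Postnikov and Pylyavskyy (see \cite{DP}), and
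Speyer \cite{Speyer} proved it in 2026 by means of a new
Littlewood--Richardson rule. Le--Nguyen \cite{LN} extended his theorem to
skew Schur functions and deduced an analogue for Newell--Littlewood
numbers. This covers types $B$, $C$ and $D$ in the \emph{stable range},
where the weights are partitions that are short compared with the rank and
the multiplicities do not depend on the group. It does not cover arbitrary
weights of a given group, or spin representations.

\subsection{Main results}

Our first result proves Conjecture~\ref{Ccfs} along line segments, for all
simple Lie algebras except $F_4$, $E_6$, $E_7$ and $E_8$.

\begin{theorem}\label{T1}
Let $\g$ be a complex semisimple Lie algebra whose simple factors have type
$A$, $B$, $C$, $D$ or $G_2$. Let $\lambda,\mu,\lambda',\mu'\in\Lambda^+$
satisfy $\lambda+\mu=\lambda'+\mu'$, and suppose that $\lambda'$ lies on
the segment joining $\lambda$ and $\mu$. Then there is an embedding of
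$\g$-modules
\[
V(\lambda)\otimes V(\mu)\hookrightarrow V(\lambda')\otimes V(\mu').
\]
In particular, if $\lambda+\mu=2\nu$ with $\nu\in\Lambda^+$, then
$(\ch V(\nu))^2-\ch V(\lambda)\ch V(\mu)$ is a nonnegative integer
combination of irreducible characters.
\end{theorem}

For the symplectic Lie algebras we prove the whole conjecture, and more. In
types $A_n$ and $C_n$, identify a dominant weight $\lambda$ with the
partition $\lambda_1\geq\dots\geq\lambda_n\geq\lambda_{n+1}=0$ for which
$\lambda(h_i)=\lambda_i-\lambda_{i+1}$.

\begin{theorem}\label{T2}
Let $\g=\mathfrak{sp}_{2n}(\C)$ or $\mathfrak{sl}_{n+1}(\C)$, and let
$\lambda,\mu,\lambda',\mu'\in\Lambda^+$ satisfy
$\lambda+\mu=\lambda'+\mu'$. Suppose that
\begin{equation}\label{Ebetween}
\lambda'_i-\lambda'_j\ \text{ lies weakly between }\ \lambda_i-\lambda_j\
\text{ and }\ \mu_i-\mu_j,\qquad 1\leq i<j\leq n+1.
\end{equation}
Then $V(\lambda)\otimes V(\mu)$ embeds in $V(\lambda')\otimes V(\mu')$. In
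particular, Conjecture~\ref{Ccfs} holds for $\mathfrak{sp}_{2n}(\C)$.
\end{theorem}

Condition \eqref{Ebetween} is \eqref{Ecfs} for the coroots
$h_i+\dots+h_{j-1}$. In type $A$ these are all the positive coroots, and
Theorem~\ref{T2} is Speyer's theorem, which our argument reproves. In type
$C$ they are only $\binom{n+1}{2}$ of the $n^2$ positive coroots.

\begin{example}
Over $\mathfrak{sp}_4(\C)$ we have
\begin{align*}
V(2,0)\otimes V(1,1)&\cong V(3,1)\oplus V(2,0)\oplus V(1,1),\\
V(2,1)\otimes V(1,0)&\cong V(3,1)\oplus V(2,2)\oplus V(2,0)\oplus V(1,1).
\end{align*}
This containment is an instance of Theorem~\ref{T2}, although \eqref{Ecfs}
fails for the coroot $h_1+2h_2$. More generally, \eqref{Ebetween} holds
when $\lambda'$ and $\mu'$ are the coordinatewise maximum and minimum of
$\lambda$ and $\mu$. So the corresponding inequality of \cite{LPP} for
Schur functions is also valid for symplectic characters.
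\end{example}

We next return to the parabolic Verma modules $M(\lambda,J)$ studied in
\cite{KMS}. Here $J$ is a set of nodes of the Dynkin diagram, and $\lambda$
is any complex weight with $\lambda(h_i)\in\Z_{\geq0}$ for all $i\in J$.

\begin{corollary}\label{Cverma}
Let $\g$ be any complex semisimple Lie algebra, and suppose that $J$ has no
connected component of type $E$ or $F$. If $\lambda,\mu,\nu$ are weights as
above with $\lambda+\mu=2\nu$, then
\[
(\ch M(\nu,J))^2-\ch M(\lambda,J)\ch M(\mu,J)
\]
is a (possibly infinite) sum of characters $\ch M(\kappa,J)$.
\end{corollary}

Finally, our inequalities have a graded refinement. Let
$V(\lambda)*V(\mu)$ be the fusion product of Feigin--Loktev \cite{FL}, a
graded $\g[t]$-module whose definition is recalled in
Section~\ref{Sfinal}.

\begin{theorem}\label{T3}
Let $\g$ be simple. Under the hypotheses of Theorem~\ref{T1} or of
Theorem~\ref{T2}, there is a surjection of graded $\g[t]$-modules
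$V(\lambda')*V(\mu')\twoheadrightarrow V(\lambda)*V(\mu)$.
\end{theorem}

Here is the idea of the proofs. Regard the dual of
$V(\lambda)\otimes V(\mu)$ as a space of sections on $G/B\times G/B$. A
section $s(x,y)$ and its transpose $s(y,x)$ have the same leading form
along the diagonal, up to sign. The divisor of ``$\sqrt{s(x,y)s(y,x)}$''
has bidegree $(\nu,\nu)$, and a vanishing theorem turns it into an actual
section of that bidegree with the same leading form. For this to work, the
blow-up of the diagonal must be suitably log Fano, and we verify that
condition by factoring a single monomial.

Several ingredients have a history. The filtration by order of vanishing
along the diagonal underlies the Gaussian maps of Wahl \cite{Wahl} and
Kumar \cite{Kumar}. The extension step is the standard lifting argument of
birational geometry, familiar from work of Siu and Kawamata on plurigenera
(see \cite{Laz}). Our log Fano condition is a characteristic zero relative
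of the Frobenius splitting condition of Lakshmibai--Mehta--Parameswaran
\cite{LMP}. The latter was verified using products of minors by
Lauritzen--Thomsen \cite{LT} in type $A$ and by Thomsen \cite{Thomsen} in
type $C$, and the minors in Section~\ref{SAC} are modelled on theirs. What
we add is the use of the transpose to compare different tensor products,
the positivity margins needed for that comparison, and the constructions of
Section~\ref{SBD}.

\subsection*{Organization}

Section~\ref{Sback} recalls the geometric background. In
Section~\ref{Sext} we prove the extension theorem and reduce its hypothesis
to a statement about monomials. Section~\ref{SAC} proves Theorem~\ref{T2},
and Section~\ref{SBD} proves Theorem~\ref{T1}. In Section~\ref{Sfinal} we
deduce Corollary~\ref{Cverma} and Theorem~\ref{T3}, and say what remains
open.

\section{Background on flag varieties and klt pairs}\label{Sback}

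Since our readers may come from combinatorics or representation theory, we
state all the facts from algebraic geometry that we need. All varieties are
over $\C$.

\subsection{Leading forms along the diagonal}

Let $\g$ be simple, $G$ the corresponding simply connected group, and $B$ a
Borel subgroup with Lie algebra $\bb$. Put $Y=G/B$ and $d=\dim Y$, and let
$o\in Y$ be the base point, so that $T_oY=\g/\bb$. For $\lambda\in\Lambda$,
let $L(\lambda)$ be the line bundle on $Y$ whose space of sections is
$V(\lambda)^*$ if $\lambda$ is dominant, and zero otherwise. The canonical
bundle of $Y$ is $L(-2\rho)$. We also use this notation for the
$\Q$-divisor classes attached to rational weights. The class $L(\lambda)$
is ample exactly when $\lambda$ is \emph{strictly dominant}, meaning that
$\lambda(h_i)>0$ for all $i$.

Let $X$ be the blow-up of $Y\times Y$ along the diagonal $\Delta$, and let
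$E\subset X$ be the exceptional divisor. We identify $E$ with the bundle of
lines in $TY$, by differentiating in the second variable, and write
$p:E\to Y$ for the projection. Denote both $L(\lambda)\boxtimes L(\mu)$ and
its pullback to $X$ by $L(\lambda,\mu)$. In additive notation,
\begin{equation}\label{Ecanon}
K_X+E\sim-L(2\rho,2\rho)+dE.
\end{equation}

Sections of $L(\lambda,\mu)-kE$ on $X$ are the same as sections of
$L(\lambda,\mu)$ on $Y\times Y$ that vanish to order at least $k$ along
$\Delta$. Define
\[
\gr^k(\lambda,\mu):=\operatorname{image}\Big(H^0(X,L(\lambda,\mu)-kE)
\longrightarrow
H^0\big(E,\,p^*L(\lambda+\mu)\otimes\mathcal{O}_E(k)\big)\Big).
\]
The target of this restriction map depends only on $k$ and $\lambda+\mu$,
so we may compare these subspaces for different pairs with the same sum.
The restriction of $f\in\gr^k(\lambda,\mu)$ to $p^{-1}(o)$ is a homogeneous
polynomial $f_o$ of degree $k$ on $\g/\bb$.

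\begin{lemma}\label{Lswap}
For $\lambda,\mu\in\Lambda^+$ we have
$V(\lambda)^*\otimes V(\mu)^*\cong\bigoplus_{k\geq0}\gr^k(\lambda,\mu)$ as
$G$-modules. Moreover, $\gr^k(\lambda,\mu)=\gr^k(\mu,\lambda)$ for all $k$.
\end{lemma}

\begin{proof}
The order of vanishing along $\Delta$ gives a finite $G$-stable filtration
of $V(\lambda)^*\otimes V(\mu)^*$ with quotients $\gr^k(\lambda,\mu)$. The
first claim follows by complete reducibility. For the second, work in local
coordinates and trivializations. If
$s(x,y)=\sum_{|I|=k}a_I(x)(y-x)^I$ modulo terms of order $k+1$ in $y-x$,
then $s(y,x)=(-1)^k\sum_{|I|=k}a_I(x)(y-x)^I$ modulo such terms.
\end{proof}

Thus, to embed $V(\lambda)\otimes V(\mu)$ in $V(\lambda')\otimes V(\mu')$,
it suffices to prove that
\begin{equation}\label{Egoal}
\gr^k(\lambda,\mu)\subseteq\gr^k(\lambda',\mu')\qquad\text{for all }k\geq0.
\end{equation}

\subsection{Kawamata log terminal pairs}

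Let $Z$ be a smooth variety and $D$ an effective $\Q$-divisor on it. For a
proper birational morphism $\phi:Z'\to Z$ with $Z'$ smooth, put
$D_{Z'}=\phi^*D-K_{Z'/Z}$. The pair $(Z,D)$ is \emph{klt} if all
coefficients of $D_{Z'}$ are less than $1$ for every such $\phi$. It is
enough to check one log resolution. The same definition applies to a formal
product of nonzero ideal sheaves with positive rational exponents. In
either case the locus where the pair is not klt is closed.

We use the following three standard results; see \cite[\S9.1 and
\S9.5]{Laz}.

\begin{theorem}\label{Tstd}
Let $Z$ be a smooth variety.
\begin{enumerate}
\item \emph{(Kawamata--Viehweg vanishing.)} Suppose $Z$ is projective and
$N$ is an integral divisor with $N\sim_\Q K_Z+\Theta+A$. If $A$ is nef and
big, and $\Theta$ has simple normal crossing support and coefficients in
$[0,1)$, then $H^1(Z,N)=0$.

\item \emph{(Restriction.)} Let $D$ be an effective $\Q$-divisor on $Z$,
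and $Z_0$ a smooth subvariety not contained in its support. If
$(Z_0,D|_{Z_0})$ is klt, then $(Z,D)$ is klt near $Z_0$.

\item \emph{(Semicontinuity.)} Let $D$ be an effective $\Q$-divisor on
$Z\times\C$ containing no fibre $Z\times\{\tau\}$, and let $D_\tau$ be its
restriction to that fibre. If $(Z,D_0)$ is klt at a point $z$, then so is
$(Z,D_\tau)$ for some $\tau\neq0$.
\end{enumerate}
\end{theorem}

\section{Moving leading forms between tensor products}\label{Sext}

In this section $\g$ is simple, of any type.

\subsection{The extension theorem}

\begin{definition}
A rational weight $u$ is \emph{admissible} if there is an effective
$\Q$-divisor $\Gamma$ on $X$, whose support does not contain $E$, such that
$(E,\Gamma|_E)$ is klt and $L(u,-u)-(K_X+E+\Gamma)$ is ample.
\end{definition}

\begin{theorem}\label{Text}
Let $(\lambda^0,\mu^0)$, $(\lambda^1,\mu^1)$ and $(\lambda',\mu')$ be pairs
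of integral weights with the same sum. Suppose that
$u=\lambda'-(1-t)\lambda^0-t\lambda^1$ is admissible for some rational
$t\in[0,1]$. Then, for all $k$,
\[
\gr^k(\lambda^0,\mu^0)\cap\gr^k(\lambda^1,\mu^1)\subseteq
\gr^k(\lambda',\mu').
\]
\end{theorem}

\begin{proof}
Let $f\neq0$ lie in the intersection. For $i=0,1$, choose a section $s_i$
of $L(\lambda^i,\mu^i)-kE$ that restricts to $f$ on $E$. Let $\Gamma$
witness the admissibility of $u$, and put
\[
D=\Gamma+(1-t)\dv(s_0)+t\dv(s_1),\qquad M=L(\lambda',\mu')-kE.
\]
Then $D$ is effective, its support does not contain $E$, and
\begin{equation}\label{Etwo}
D|_E=\Gamma|_E+\dv(f),\qquad
M-(K_X+E+D)\sim_\Q L(u,-u)-(K_X+E+\Gamma).
\end{equation}

Let $\phi:W\to X$ be a projective log resolution of $(X,E+D)$. Let $E'$ be
the strict transform of $E$, and $\psi:E'\to E$ the induced birational
morphism. Define $D_W$ by
\[
K_W+E'+D_W=\phi^*(K_X+E+D).
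\]
Its support does not contain $E'$, and each of its components with negative
coefficient is $\phi$-exceptional. Put $N=\phi^*M-\lfloor D_W\rfloor$, and
regard sections of $N$ as rational sections of $\phi^*M$. We have
\[
N-E'\sim_\Q K_W+\big(D_W-\lfloor D_W\rfloor\big)
+\phi^*\big(M-(K_X+E+D)\big).
\]
The last term is nef and big by \eqref{Etwo}. By Theorem~\ref{Tstd}(1),
the restriction $H^0(W,N)\to H^0(E',N|_{E'})$ is surjective.

We claim that $\psi^*f$ is a section of $N|_{E'}$. Adjunction and
\eqref{Etwo} give
\[
D_W|_{E'}=\psi^*(D|_E)-K_{E'/E}
=\psi^*\dv(f)+\big(\psi^*(\Gamma|_E)-K_{E'/E}\big).
\]
The coefficients of the last bracket are less than $1$, because
$(E,\Gamma|_E)$ is klt. So the integral divisor
$\lfloor D_W\rfloor|_{E'}-\psi^*\dv(f)$ has all coefficients less than $1$,
hence at most $0$. This proves the claim.

Lift $\psi^*f$ to a section of $N$. As a rational section of $\phi^*M$, the
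lift has poles only on $\phi$-exceptional divisors. It therefore descends
to a regular section of $M$ on the smooth variety $X$, and this section
restricts to $f$ on $E$.
\end{proof}

\subsection{A monomial criterion for admissibility}

Fix linear coordinates $x_1,\dots,x_d$ on $\g/\bb$ and integers
$w(x_1),\dots,w(x_d)$, and extend $w$ additively to monomials. If a
polynomial has a unique monomial on which $w$ is largest, we call it the
\emph{leading monomial}.

\begin{definition}
A monomial $\mm$ of degree $k$ \emph{occurs in} $(\lambda,\mu)$ if it is
the leading monomial of $f_o$ for some $f\in\gr^k(\lambda,\mu)$. A
\emph{factorization} is an identity
\[
x_1x_2\cdots x_d=\prod_a\mm_a^{c_a},
\]
with finitely many factors, in which $c_a\in\Q_{>0}$ and $\mm_a$ occurs in
a pair $(\lambda^a,\mu^a)$ of dominant weights. Its \emph{cost} is
$\sum_a c_a(\lambda^a,\mu^a)$.
\end{definition}

\begin{proposition}\label{Pcrit}
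Suppose there is a factorization of cost $(\gamma,\gamma')$. If $u$ is a
rational weight such that $2\rho+u-\gamma$ and $2\rho-u-\gamma'$ are
strictly dominant, then $u$ is admissible.
\end{proposition}

\begin{proof}
Let $k_a=\deg\mm_a$, so that $\sum_ac_ak_a=d$. Choose
$f_a\in\gr^{k_a}(\lambda^a,\mu^a)$ such that $g_a=(f_a)_o$ has leading
monomial $\mm_a$. Fix a rational $\epsilon\in(0,1)$, and put
$c'_a=(1-\epsilon)c_a$.

We begin with one fibre of $p$. The expressions
\[
g_{a,\tau}=\tau^{w(\mm_a)}g_a\big(\tau^{-w(x_1)}x_1,\dots,
\tau^{-w(x_d)}x_d\big)
\]
are polynomials in $x$ and $\tau$, and $g_{a,0}$ is a nonzero multiple of
$\mm_a$. Thus $\sum_ac'_a\dv(g_{a,0})=(1-\epsilon)\dv(x_1\cdots x_d)$,
which is klt on $\C^d$. For $\tau\neq0$, the divisors of the $g_{a,\tau}$
are obtained from those of the $g_a$ by one linear change of coordinates.
By Theorem~\ref{Tstd}(3), the pair $(\C^d,\sum_ac'_a\dv(g_a))$ is klt at
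the origin. By homogeneity it is klt everywhere, and hence so is the
corresponding pair on $\mathbb{P}^{d-1}=p^{-1}(o)$. By
Theorem~\ref{Tstd}(2), $(E,\sum_ac'_a\dv(f_a))$ is klt near $p^{-1}(o)$.

Next we use the group. Let $\mathcal{I}_a\subseteq\mathcal{O}_E$ be the
base ideal of the linear system $\gr^{k_a}(\lambda^a,\mu^a)$. The locus
where $(E,\prod_a\mathcal{I}_a^{c'_a})$ is not klt is $G$-stable. It misses
$p^{-1}(o)$, since $\mathcal{I}_a$ contains the local equation of $f_a$. As
$G$ is transitive on $Y$, this locus is empty.

Now fix an integer $R>\max_ac_a$. For each $a$ choose $R$ general sections
$s_{a,1},\dots,s_{a,R}$ of $L(\lambda^a,\mu^a)-k_aE$, and set
\[
\Gamma=\sum_a\frac{c'_a}{R}\sum_{j=1}^R\dv(s_{a,j}).
\]
On a log resolution of the ideals $\mathcal{I}_a$, the pullback of
$\dv(s_{a,j})|_E$ is the divisor of $\mathcal{I}_a$ plus a general member
of a base point free system. By Bertini's theorem, these general members
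form a simple normal crossing divisor together with the fixed and
exceptional components. They have coefficients $c'_a/R<1$. Hence
$(E,\Gamma|_E)$ is klt.

Finally, $\Gamma\sim_\Q(1-\epsilon)(L(\gamma,\gamma')-dE)$, so
\eqref{Ecanon} gives
\[
L(u,-u)-(K_X+E+\Gamma)\sim_\Q
\big(L(2\rho+u-\gamma,\ 2\rho-u-\gamma')-\epsilon dE\big)
+\epsilon L(\gamma,\gamma').
\]
The bracket is ample for small $\epsilon$, since $-E$ is relatively ample
over $Y\times Y$. The last term is nef. Thus $u$ is admissible.
\end{proof}

\subsection{Two sources of leading forms}

Let $V$ be a finite-dimensional $G$-module with a basis $\mathcal{B}$.
Suppose that $e_1,\dots,e_l\in\mathcal{B}$ are such that the span of
$e_1,\dots,e_a$ is $B$-stable for every $a\leq l$. Let $\varpi_a$ be the
weight of $e_1\wedge\dots\wedge e_a$, with $\varpi_0=0$. Each $y\in Y$ then
determines an $a$-dimensional subspace $V_a(y)\subseteq V$, and each linear
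form on $\wedge^aV\otimes\wedge^bV$ gives a section of
$L(\varpi_a,\varpi_b)$.

For $i\leq l$, $v\in\mathcal{B}\setminus\{e_1,\dots,e_i\}$ and $\xi\in\g$,
let $x_{i,v}(\xi)$ be the coefficient of $v$ in $\xi e_i$. This is a linear
form on $\g/\bb$.

\begin{lemma}\label{Lminor}
Let $0\leq a,b\leq l$. Let $I\subseteq\{1,\dots,\min(a,b)\}$ and
$S\subseteq\mathcal{B}\setminus\{e_1,\dots,e_{\max(a,b)}\}$ both have size
$k$. Then $\det(x_{i,v})_{i\in I,\,v\in S}=f_o$ for some
$f\in\gr^k(\varpi_a,\varpi_b)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lswap} we may assume $a\geq b$. Consider the equivariant map
\begin{gather*}
\Psi:\wedge^aV\otimes\wedge^bV\longrightarrow
\wedge^{a+k}V\otimes\wedge^{b-k}V,\\
\theta\otimes(v_1\wedge\dots\wedge v_b)\longmapsto
\sum_{|H|=k}\pm\Big(\theta\wedge\bigwedge_{i\in H}v_i\Big)\otimes
\bigwedge_{i\notin H}v_i,
\end{gather*}
where $H\subseteq\{1,\dots,b\}$ and the signs are the shuffle signs.
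Evaluate it at $(o,\exp(\xi)o)$, with $\theta=e_1\wedge\dots\wedge e_a$ and
$v_i=\exp(\xi)e_i$. Since $\theta\wedge e_i=0$ for $i\leq b$, the result is
\[
\sum_{|H|=k}\pm\Big(\theta\wedge\bigwedge_{i\in H}\xi e_i\Big)\otimes
\bigwedge_{i\notin H}e_i
\]
plus terms of order at least $k+1$ in $\xi$. By equivariance, all
coordinates of $\Psi$ vanish to order at least $k$ along $\Delta$. The
coordinate at
$(\theta\wedge\bigwedge_{v\in S}v)\otimes\bigwedge_{i\notin I}e_i$ gives
the required minor, up to sign.
\end{proof}

\begin{lemma}\label{Lquad}
Suppose $V$ has a $G$-invariant symmetric bilinear form
$\langle\,,\rangle$ for which the span of $e_1,\dots,e_k$ is isotropic,
where $1\leq k\leq l$. Put
$\eta(\xi)=\sum_{v\in\mathcal{B}\setminus\{e_1,\dots,e_k\}}x_{k,v}(\xi)v$.
Then $\langle\eta,\eta\rangle=f_o$ for some $f\in\gr^2(\varpi_k,\varpi_k)$.
\end{lemma}

\begin{proof}
Let $\iota:\wedge^kV\to V$ be contraction with
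$e_1^*\wedge\dots\wedge e_{k-1}^*$. Consider the section $s$ given by
$\theta\otimes\theta'\mapsto\langle\iota\theta,\iota\theta'\rangle$. Near
$o$, trivialize $L(\varpi_k)$ by the Pl\"ucker coordinate at
$e_1\wedge\dots\wedge e_k$. Then
$s(y,y')=\langle\varphi(y),\varphi(y')\rangle$, where $\varphi(y)$ is the
unique vector in $V_k(y)$ whose coordinates at $e_1,\dots,e_k$ are
$(0,\dots,0,1)$. Each $\varphi(y)$ is isotropic, so
\[
-2s(y,y')=\langle\varphi(y')-\varphi(y),\ \varphi(y')-\varphi(y)\rangle.
\]
Thus $s$ vanishes to order at least $2$ along a dense open subset of
$\Delta$, and hence along $\Delta$. The derivative of $\varphi$ at $o$ is
$\eta$, and the lemma follows.
\end{proof}

\section{The Chari--Fourier--Sagaki conjecture in types $A$ and $C$}
\label{SAC}

In this section $\g=\mathfrak{sl}_{n+1}(\C)$ or $\mathfrak{sp}_{2n}(\C)$.
In both cases we represent a rational weight $u$ by a vector
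$(u_1,\dots,u_{n+1})$, taken modulo constant vectors, with
$u(h_i)=u_i-u_{i+1}$.

\subsection{Admissible weights}

\begin{proposition}\label{PAC}
If $|u_i-u_j|<1$ for all $i,j$, then $u$ is admissible.
\end{proposition}

\begin{proof}
Let $V$ be the defining representation, with basis $e_1,\dots,e_m$, where
$m=n+1$ or $2n$. In type $C$, let the symplectic form pair $e_i$ with
$e_{m+1-i}$. Take $B$ upper triangular and $l=n$, so that
$\varpi_a=\omega_a$.

Write $x_{ij}(\xi)$ for the coefficient of $e_j$ in $\xi e_i$. In type $A$,
the $x_{ij}$ with $i<j$ are coordinates on $\g/\bb$. In type $C$ we have
$x_{ij}=\pm x_{m+1-j,\,m+1-i}$, and the coordinates are the $x_{ij}$ with
$i<j$ and $i+j\leq m+1$. Put
\begin{equation}\label{Ew}
w(x_{ij})=-(i+j-m-1)^2,
\end{equation}
which is compatible with these identifications. Let $\ma_s$ be the product
of the coordinates $x_{ij}$ with $i+j=s$. In both types, the product of all
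the coordinates is $\ma_3\ma_4\cdots\ma_{2n+1}$.

Consider the minor of $(x_{ij})$ whose rows and columns are those appearing
in $\ma_s$. The sum of the indices $i+j$ is the same for all of its terms.
By strict convexity of the square, $w$ is largest exactly on the term in
which every $i+j$ equals $s$. So the leading monomial of this minor is
$\ma_s$. Its rows are smaller than $s/2$ and its columns are larger than
$s/2$. By Lemma~\ref{Lminor}:
\begin{itemize}
\item for $1\leq k\leq n$, the monomial $\ma_{2k+1}$ occurs in
$(\omega_k,\omega_k)$;
\item for $2\leq k\leq n$, the monomial $\ma_{2k}$ occurs in
$(\omega_a,\omega_b)$ for all $a,b\in\{k-1,k\}$.
\end{itemize}

Let $p_k,p'_k\in(0,1)$ be rational, for $2\leq k\leq n$. Divide the
exponent of $\ma_{2k}$ among its four pairs according to the product of the
distributions $(p_k,1-p_k)$ and $(p'_k,1-p'_k)$ on $\{k-1,k\}$. This gives
a factorization of cost $(\gamma,\gamma')$, where
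\[
\gamma=\rho+\sum_{k=2}^n\big(p_k\omega_{k-1}+(1-p_k)\omega_k\big),
\]
and $\gamma'$ is given by the same formula with $p'_k$. With the
conventions $p_1=1$ and $p_{n+1}=0$, we get
\begin{equation}\label{Eslack}
(2\rho+u-\gamma)(h_k)=(p_k+u_k)-(p_{k+1}+u_{k+1}),\qquad 1\leq k\leq n.
\end{equation}

By hypothesis there are rationals $c$ and $\delta>0$ such that
$q_k=c-u_k-k\delta$ lies in $(0,1)$ for all $1\leq k\leq n+1$. The sequence
$q_k+u_k$ is strictly decreasing. Take $p_k=q_k$ for $2\leq k\leq n$. As
$p_1>q_1$ and $p_{n+1}<q_{n+1}$, all the numbers \eqref{Eslack} are
positive. Choose the $p'_k$ in the same way for $-u$, and apply
Proposition~\ref{Pcrit}.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We prove \eqref{Egoal}. Fix $k$, and let
\[
\Sigma=\{\kappa\in\Lambda:\
\gr^k(\lambda,\mu)\subseteq\gr^k(\kappa,\ \lambda+\mu-\kappa)\}.
\]
Then $\lambda\in\Sigma$, and $\mu\in\Sigma$ by Lemma~\ref{Lswap}. Consider
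those $\kappa\in\Sigma$ for which \eqref{Ebetween} holds with $\kappa$ in
place of $\lambda$. Among them, choose one for which
$\sum_{i<j}|\zeta_i-\zeta_j|$ is least, where $\zeta=\lambda'-\kappa$. We
must show that $\zeta$ is a constant vector.

Suppose not. Let $A$ be the set of indices at which $\zeta$ is largest, and
let $\mathbf{1}_A$ be its indicator vector. Put $\theta=\mu-\kappa$. For
$i\in A$ and $j\notin A$, condition \eqref{Ebetween} gives
\begin{equation}\label{Egap}
\theta_i-\theta_j\geq\zeta_i-\zeta_j\geq1.
\end{equation}
Hence, for small rational $t>0$, any two coordinates of
$u=\mathbf{1}_A-t\theta$ differ by less than $1$. So $u$ is admissible by
Proposition~\ref{PAC}. Since $u=(\kappa+\mathbf{1}_A)-(1-t)\kappa-t\mu$,
Theorem~\ref{Text} shows that $\kappa+\mathbf{1}_A\in\Sigma$. By
\eqref{Egap}, this weight again satisfies \eqref{Ebetween}, and it gives a
smaller sum. This is a contradiction.
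\end{proof}

Iterating the theorem gives an inequality for any number of factors.

\begin{corollary}
In types $A$ and $C$, if $\lambda^1,\dots,\lambda^r,\nu\in\Lambda^+$
satisfy $\lambda^1+\dots+\lambda^r=r\nu$, then
$V(\lambda^1)\otimes\dots\otimes V(\lambda^r)$ embeds in
$V(\nu)^{\otimes r}$.
\end{corollary}

\begin{proof}
If two of the partitions differ by at least $2$ in some part, replace them
by the coordinatewise floor and ceiling of their average. This move
satisfies \eqref{Ebetween} and lowers the sum of the squares of all the
parts. When no move is left, the $i$th parts differ by at most $1$ and have
the integer mean $\nu_i$, so they all equal $\nu_i$.
\end{proof}

\section{Log-concavity in types $B$, $D$ and $G_2$}\label{SBD}

For Theorem~\ref{T1} we only need the weight $0$ to be admissible. In this
section every pair of weights has the form $(\gamma,\gamma)$, and we
abbreviate it to $\gamma$.

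\subsection{Orthogonal Lie algebras}

Here the natural factorization into minors has cost exactly $2\rho$, which
leaves no margin for Proposition~\ref{Pcrit}. We create a margin by
singling out an anisotropic vector and using the quadrics of
Lemma~\ref{Lquad}.

\begin{proposition}\label{PBD}
For $\g=\mathfrak{so}_{m+1}(\C)$ with $m\geq4$, the weight $0$ is
admissible.
\end{proposition}

\begin{proof}
Let $V$ have basis $e_1,\dots,e_m,z$, where
\[
\langle e_i,e_j\rangle=\delta_{i+j,\,m+1},\qquad
\langle e_i,z\rangle=0,\qquad\langle z,z\rangle=1.
\]
Put $l=\lfloor m/2\rfloor$. For either parity of $m$, the variety $Y$
parametrizes isotropic flags $V_1\subset\dots\subset V_l$, and we let $o$
be the flag defined by $e_1,\dots,e_l$. We have $\varpi_k=\omega_k$ for
$k<l$, while $\varpi_l$ is $2\omega_l$ in type $B_l$ and
$\omega_l+\omega_{l+1}$ in type $D_{l+1}$. So a combination of
$\varpi_1,\dots,\varpi_l$ with positive coefficients is strictly dominant.
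If $\varepsilon_i$ is the weight of $e_i$, then
\begin{equation}\label{Erho}
2\rho=\sum_{i=1}^l(m+1-2i)\varepsilon_i
=\sum_{s=2}^m\varpi_{\lfloor s/2\rfloor}.
\end{equation}

Let $x_{ij}(\xi)$ and $y_i(\xi)$ be the coefficients of $e_j$ and of $z$ in
$\xi e_i$. Then $x_{ij}=-x_{m+1-j,\,m+1-i}$, and in particular $x_{ij}=0$
when $i+j=m+1$. The forms
\[
x_{ij}\quad(i<j,\ i+j\leq m),\qquad y_1,\dots,y_l
\]
are linearly independent on $\g$, and their common kernel is $\bb$. So they
are coordinates on $\g/\bb$. Define $w(x_{ij})$ by \eqref{Ew}, and put
$w(y_i)=Ci$ for a large integer $C$. For $2\leq s\leq m$, let $\ma_s$ be
the product of the coordinates $x_{ij}$ with $i+j=s$; thus $\ma_2=1$. We
claim that:
\begin{enumerate}
\item $\ma_{2k+1}$ occurs in $\varpi_k$, for $3\leq 2k+1\leq m$;
\item $\ma_{2k}$ occurs in $\varpi_{k-1}$, for $1\leq k\leq l$;
\item $y_k\ma_{2k}$ occurs in $\varpi_k$, for $1\leq k\leq l$;
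\item $y_k^2$ occurs in $\varpi_k$, for $1\leq k\leq l$.
\end{enumerate}

The convexity argument in the proof of Proposition~\ref{PAC} again shows
that $\ma_s$ is the leading monomial of the minor with the same rows and
columns. So (1) and (2) follow from Lemma~\ref{Lminor}. For (3), apply that
lemma to the rows $1,\dots,k$ and the columns $e_{k+1},\dots,e_{2k-1},z$,
and expand along the last column. Since $C$ is large, the leading monomial
comes from $y_k$ times its cofactor, and this cofactor is the minor used in
(2). For (4), the quadric of Lemma~\ref{Lquad} is $y_k^2$ plus a polynomial
in the $x_{ij}$.

Now put $t_k=3^{-k}$ for $1\leq k\leq l$, and $t_{l+1}=0$. The product of
all the coordinates equals
\[
\prod_{3\leq2k+1\leq m}\ma_{2k+1}\ \cdot\
\prod_{k=1}^l\,(y_k\ma_{2k})^{1-t_k}\,(y_k^2)^{t_k/2}\,\ma_{2k}^{\,t_k}.
\]
By (1)--(4) and \eqref{Erho}, this factorization has cost
\[
\sum_{3\leq2k+1\leq m}\varpi_k+
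\sum_{k=1}^l\Big(\big(1-\tfrac{t_k}{2}\big)\varpi_k+t_k\varpi_{k-1}\Big)
=2\rho-\sum_{k=1}^l\Big(\frac{t_k}{2}-t_{k+1}\Big)\varpi_k.
\]
Every coefficient $t_k/2-t_{k+1}$ is positive, so Proposition~\ref{Pcrit}
applies.
\end{proof}

\subsection{Type $G_2$}

\begin{proposition}\label{PG}
For $\g$ of type $G_2$, the weight $0$ is admissible.
\end{proposition}

\begin{proof}
Let $\alpha$ and $\beta$ be the short and long simple roots. The
seven-dimensional representation is orthogonal, and has a basis
$e_1,\dots,e_7$ of weights
\[
2\alpha+\beta,\quad\alpha+\beta,\quad\alpha,\quad0,\quad-\alpha,\quad
-\alpha-\beta,\quad-2\alpha-\beta.
\]
Take $l=2$, so that $\varpi_1=\omega_1$ and $\varpi_2=\omega_2$. Let $y$,
$x_i$ $(0\leq i\leq3)$ and $z$ be the coordinates on $\g/\bb$ belonging to
the roots $-\alpha$, $-i\alpha-\beta$ and $-3\alpha-2\beta$. The weight
spaces are lines, so by $\mathfrak{sl}_2$-theory a root vector maps $e_i$
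to a nonzero multiple of $e_j$ whenever the weights allow it. Up to nonzero
scalars, the forms $x_{i,e_j}$ are therefore
\[
\begin{array}{c|cccccc}
 &e_2&e_3&e_4&e_5&e_6&e_7\\ \hline
i=1&y&x_1&x_2&x_3&z&0\\
i=2& &x_0&x_1&x_2&0&z
\end{array}
\]
Put $w(x_0)=2$ and $w(x_2)=1$, and let $w$ vanish on the other coordinates.

By Lemma~\ref{Lminor}, each of $y$, $x_1$ and $z$ occurs in $\omega_1$. The
$2\times2$ minors in the columns $e_3,e_5$ and $e_3,e_7$ show that $x_0x_3$
and $x_1z$ occur in $\omega_2$. The quadric of Lemma~\ref{Lquad} for $k=1$
is a combination of $yz$, $x_1x_3$ and $x_2^2$. It contains $x_2^2$ because
$\langle e_4,e_4\rangle\neq0$, so $x_2^2$ occurs in $\omega_1$. The
factorization
\[
y\,x_0x_1x_2x_3\,z
=y\cdot(x_2^2)^{1/2}\cdot x_1^{1/8}\cdot z^{1/8}\cdot(x_0x_3)\cdot
(x_1z)^{7/8}
\]
has cost $\frac74\omega_1+\frac{15}{8}\omega_2$, and
Proposition~\ref{Pcrit} applies.
\end{proof}

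\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Each $V(\lambda)$ is an external tensor product over the simple factors of
$\g$, so we may assume that $\g$ is simple. The weight $0$ is admissible by
Propositions~\ref{PAC}, \ref{PBD} and~\ref{PG}. As the weights are
integral, $\lambda'=(1-t)\lambda+t\mu$ for a rational $t\in[0,1]$. Now
Lemma~\ref{Lswap} and Theorem~\ref{Text} give
\[
\gr^k(\lambda,\mu)=\gr^k(\lambda,\mu)\cap\gr^k(\mu,\lambda)
\subseteq\gr^k(\lambda',\mu')
\]
for all $k$. This is \eqref{Egoal}.
\end{proof}

\section{Parabolic Verma modules and fusion products}\label{Sfinal}

\subsection{Parabolic Verma modules}

Let $\mathfrak{l}$ be the Levi subalgebra attached to $J$, and
$\mathfrak{u}^-$ the sum of the negative root spaces outside
$\mathfrak{l}$. Let $V_J(\lambda)$ be the finite-dimensional simple
$\mathfrak{l}$-module of highest weight $\lambda$. The
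Poincar\'e--Birkhoff--Witt theorem gives
$\ch M(\lambda,J)=\ch U(\mathfrak{u}^-)\ch V_J(\lambda)$; see
\cite[\S3.1]{KMS}.

\begin{proof}[Proof of Corollary~\ref{Cverma}]
The centre of $\mathfrak{l}$ acts by the same character on
$V_J(\lambda)\otimes V_J(\mu)$ and on $V_J(\nu)^{\otimes2}$. By
Theorem~\ref{T1} for $[\mathfrak{l},\mathfrak{l}]$, the first
$\mathfrak{l}$-module embeds in the second. If $Q$ is the quotient, then
\[
(\ch M(\nu,J))^2-\ch M(\lambda,J)\ch M(\mu,J)
=\ch U(\mathfrak{u}^-)\cdot\ch\big(U(\mathfrak{u}^-)\otimes Q\big).
\]
With the adjoint action on the first factor,
$U(\mathfrak{u}^-)\otimes Q$ is a direct sum of modules $V_J(\kappa)$. Each
summand contributes $\ch M(\kappa,J)$.
\end{proof}

\subsection{Fusion products}

Let $\g[t]$ act on $V(\lambda)\otimes V(\mu)$ by evaluation at $t=0$ in the
first factor and at $t=1$ in the second. The product
$v_\lambda\otimes v_\mu$ of highest weight vectors is cyclic, and the
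degree in $t$ gives the increasing filtration
\[
F_k=U(\g)\cdot\big(v_\lambda\otimes U_{\leq k}(\g)v_\mu\big),
\qquad F_{-1}=0.
\]
The \emph{fusion product} $V(\lambda)*V(\mu)$ is the graded $\g[t]$-module
$\bigoplus_kF_k/F_{k-1}$.

\begin{proof}[Proof of Theorem~\ref{T3}]
The ideal $t^2\g[t]$ acts by zero on the fusion product. The cyclic vector
is a highest weight vector of weight $\lambda+\mu$, and it is killed by
$t\bb$. So the fusion product is a quotient of the universal graded
$\g[t]$-module $P$ with these properties. Its graded pieces are
\[
P_k=U(\g)\otimes_{U(\bb)}\big(\operatorname{Sym}^k(\g/\bb)\otimes
\C_{\lambda+\mu}\big).
\]
The $B$-equivariant map $f\mapsto f_o$ induces a $\g$-invariant pairing of
$P_k$ with $H^0(E,p^*L(\lambda+\mu)\otimes\mathcal{O}_E(k))$. Both $P$ and
this pairing depend only on $\lambda+\mu$.

A section $s\in V(\lambda)^*\otimes V(\mu)^*$ annihilates $F_{k-1}$ exactly
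when it vanishes to order at least $k$ along $\Delta$. In that case, if $f$
is its image in $\gr^k(\lambda,\mu)$, then
$s(v_\lambda\otimes\xi^kv_\mu)=k!\,f_o(\xi)$ for $\xi\in\g$. It follows
that the kernel of $P_k\to F_k/F_{k-1}$ is the annihilator of
$\gr^k(\lambda,\mu)$. The proofs of Theorems~\ref{T1} and~\ref{T2}
established \eqref{Egoal}. So the kernel for $(\lambda',\mu')$ is contained
in the kernel for $(\lambda,\mu)$, which gives the surjection.
\end{proof}

\begin{remark}
Two parts of Conjecture~\ref{Ccfs} are not settled here. First, we prove
nothing for $F_4$, $E_6$, $E_7$ and $E_8$. Section~\ref{Sext} applies to
these types, so Theorem~\ref{T1} would follow for each of them from a
single factorization of cost $(\gamma,\gamma)$ with $2\rho-\gamma$ strictly
dominant. We do not know whether such factorizations exist. Second, in
types $B$, $D$ and $G_2$ we obtain the conjecture only along segments,
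because the margins found in Section~\ref{SBD} are too small for the
stepwise argument of Section~\ref{SAC}.
\end{remark}

\end{document}
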